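# Robust moment estimation with fewer samples and without certificates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We strengthen the robust mean and covariance theorem of Kothari and Steurer in two directions. Under their own hypothesis, we give a tradeoff between sample size and error below the $d^{k/2}$ threshold, for every even $k\ge4$, with a matching low-degree lower bound. Without any certifiability hypothesis, we reduce the best known dimension loss from $d^{(k-2)/(4k)}$ to $d^{(k-2)/(8k-8)+\eta}$. In particular, the $2\to4$ norm can be approximated in polynomial time within $O(d^{1/12+\eta})$, improving the factor $d^{1/8}$ of Hopkins and Tiegel.

## 1. Results

### Setting

Let $k=2m\ge4$. Let $X\in\mathbb R^d$ have mean $\mu$ and covariance $\Sigma\succ0$, and put $Z=\Sigma^{-1/2}(X-\mu)$. We call $X$

- **$(k,B)$-bounded** if the polynomial $B^k|u|^k-\mathbb E\langle Z,u\rangle^k$ is nonnegative;
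- **$(k,B)$-certified** if this polynomial is a sum of squares (SoS);
- **$\sigma$-subexponential** if $\Pr[|\langle Z,u\rangle|>\sigma t]\le2e^{-t}$ for all unit $u$ and all $t\ge0$.

A $k$-certifiably $C$-subgaussian distribution in the sense of [KS] is $(k,\sqrt{Ck})$-certified: average its certificate over $u\mapsto-u$ and homogenize.

We receive $n$ independent samples, of which an adversary has replaced at most $\varepsilon n$, where $\varepsilon\ge1/n$. An estimator has **accuracy $s$** if
$$|\Sigma^{-1/2}(\hat\mu-\mu)|=O(\varepsilon s),\qquad \|\Sigma^{-1/2}\hat\Sigma\Sigma^{-1/2}-I\|=O(\varepsilon s^2).$$
Unsubscripted $O(\cdot)$ hides absolute constants.

### The best previous results

1. **The source theorem.** Kothari and Steurer [KS, Theorem 1.2] obtain accuracy $s=B\varepsilon^{-1/k}$, with $B=\sqrt{Ck}$, when $\varepsilon s^2$ is small. They use $(C+d)^{O(k)}$ samples, and their sampling lemma asks for more than $d^{k/2}$.

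2. **Certified classes.** If $Z$ is $O(1)$-subgaussian, then $X$ is $(k,O(\sqrt k))$-certified [DHPT1]. If $X$ is log-concave, it is $(k,O(k))$-certified [Sto].

3. **Fewer samples.** For subgaussian data, Diakonikolas, Hopkins, Pensia and Tiegel [DHPT2] obtain covariance error roughly $\sqrt\varepsilon+(\varepsilon^2d^{2+\gamma}/n)^{1/4}$ in time $n^{O(1/\gamma)}$. They reach the low-degree threshold $n=\tilde O(\varepsilon^2d^2+d)$ for constant error only in quasi-polynomial time. Their bound does not go below the fourth-moment rate.

4. **No certificate.** Hopkins and Tiegel [HT] show that every $(k,B)$-bounded distribution has an SoS certificate with constant $d^{(k-2)/(4k)}B$. This gives accuracy $d^{(k-2)/(4k)}B\varepsilon^{-1/k}$, and a $d^{(k-2)/(4k)}$-approximation of the $2\to k$ norm.

### What is new

Put
$$\beta_k=\frac{k-2}{8(k-1)},\qquad \Lambda=10k\ln n,\qquad \lambda=2^k\Lambda^2,\qquad \lambda_\sigma=(1+\sigma\Lambda)^k\lambda .$$

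**Theorem 1.** There is an absolute constant $c>0$ with the following property. In each case below, if $\varepsilon s^2\le c$, an algorithm that knows the parameters achieves accuracy $s$ with probability at least $1-1/n$.

**(a) The hypothesis of [KS].** If $X$ is $(k,B)$-certified and $n\ge\lambda d^{m-1}/\varepsilon^2$, then
$$s=B\varepsilon^{-1/k}\Big(1+\frac{\lambda d^{m}}{\varepsilon n}\Big)^{\frac{2}{k(k+2)}}.$$

**(b) Light tails.** If $X$ is $(k,B)$-certified and $\sigma$-subexponential, and $n\ge\lambda_\sigma d^{m-1}/c$, then
$$s=B\varepsilon^{-1/k}\Big(1+\frac{\lambda_\sigma d^{m}}{n}\Big)^{\frac1{2k}},$$
with an additional sampling error $O(\sqrt{\lambda_\sigma d/n})$ in both estimates.

**(c) No certificate.** If $X$ is only $(k,B)$-bounded, $0<\eta\le1$, and $n\ge\lambda d^m/\varepsilon^2$, then
$$s=d^{\beta_k+\eta}B\varepsilon^{-1/k}.$$

The algorithm solves at most $n+1$ SoS programs. Their degree is $k$ in (a) and (b), and $O(k^4/\eta)$ in (c).

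Part (c) rests on the following worst-case statement.

**Theorem 2.** Let $y\in\mathbb R^d$ be any random vector with $\mathbb E\langle y,u\rangle^k\le|u|^k$ for all $u$, and let $0<\eta\le1$. For some $\ell=O(k^4/\eta)$, every degree-$\ell$ pseudo-expectation satisfying $|u|^2\le1$ obeys
$$\big(\tilde{\mathbb E}\,\mathbb E\langle y,u\rangle^k\big)^{1/k}\le36\,d^{\beta_k+\eta}.$$

Take $y$ to be a suitably scaled random row of a matrix with $d$ columns. Then SoS approximates the value of its $2\to k$ norm within $36d^{\beta_k+\eta}$, in polynomial time for fixed $k$ and $\eta$.

The table compares these results with earlier ones, omitting logarithms and $\eta$.

| Problem | Previous | This paper |
|---|---|---|
| $2\to4$ norm approximation | $d^{1/8}$ [HT] | $d^{1/12}$ |
| $2\to k$ norm, large $k$ | $d^{1/4}$ [HT] | $d^{1/8}$ |
| Tolerated $\varepsilon$ for covariance, no certificate | $d^{-1/2}$ for every $k$ [HT] | $d^{-k/(4k-4)}$ |
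| Covariance error, only a certified fourth moment | $\sqrt\varepsilon$, with more than $d^2$ samples [KS] | $\sqrt\varepsilon+(\varepsilon^2d^2/n)^{1/6}$ for $n\ge d/\varepsilon^2$ |
| Constant covariance error from $\varepsilon^2d^2+d$ samples | subgaussian, quasi-polynomial time [DHPT2] | subgaussian or log-concave, degree-4 SoS |

For $k\ge6$, the usual bound on the empirical moment matrix gives exponent $1/k$ in part (b), where we obtain $1/(2k)$. Theorem 3 in Section 6 shows that the exponents in both (a) and (b) are optimal against low-degree tests, for every $k$.

We do not claim that $\beta_k$ is optimal, and Theorem 2 does not produce a maximizing vector. Whether all subexponential distributions have dimension-free certificates [DHPT1] is not settled here.

## 2. Preliminaries

For polynomials, $f\preceq g$ means that $g-f$ is SoS. For matrices, $\preceq$ is the semidefinite order.

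A degree-$\ell$ pseudo-expectation is a linear functional on polynomials of degree at most $\ell$ with $\tilde{\mathbb E}1=1$ and $\tilde{\mathbb E}q^2\ge0$. It satisfies a constraint $g\ge0$ if $\tilde{\mathbb E}[gq^2]\ge0$ whenever the degree permits. Optimizing over these functionals is a semidefinite program. Our programs have explicit ball constraints, and as usual we suppress numerical precision.

**Hölder's inequality.** Nonnegative binary forms are SoS, so the weighted AM–GM inequality for two polynomials has an SoS proof. Optimizing its scale gives, for any functional $\mathcal L$ that is nonnegative on squares,
$$\mathcal L[f^jg^{p-j}]\le\mathcal L[f^p]^{j/p}\,\mathcal L[g^p]^{1-j/p}\qquad(p\text{ even},\ 0\le j\le p).\tag{1}$$
This applies to $\mathcal L=\tilde{\mathbb E}\,\mathbb E$. Minkowski's inequality follows from (1) in the usual way.

**Matrix Chernoff bound.** If $W_i$ are independent $N\times N$ matrices with $0\preceq W_i\preceq bI$, then with probability at least $1-Ne^{-\Lambda}$,
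$$\sum_iW_i\preceq2\sum_i\mathbb EW_i+\Lambda bI.\tag{2}$$
This is Markov's inequality combined with two facts from [Tro]:
$$\mathbb E\operatorname{tr}\exp\sum_i\big(W_i/b-\log\mathbb Ee^{W_i/b}\big)\le N,\qquad \log\mathbb Ee^{W_i/b}\preceq(e-1)\mathbb EW_i/b.$$

We use (2) and other tail bounds $O(n^2)$ times, each with failure probability at most $2n^{m+1}e^{-\Lambda}$. The total is below $1/n$, and we assume throughout that none fails.

For example, let $y_1,\dots,y_n$ be independent copies of $y$ with $|y|^2\le R$. Applying (2) to $y_i^{\otimes j}(y_i^{\otimes j})^\top$ shows that, for $j\le m$ and every $\tilde{\mathbb E}$ satisfying $|u|^2\le1$,
$$\frac1n\sum_i\tilde{\mathbb E}\langle y_i,u\rangle^{2j}\le2\,\tilde{\mathbb E}\,\mathbb E\langle y,u\rangle^{2j}+\frac{\Lambda R^j}{n}.\tag{3}$$

## 3. Proof of Theorem 2

Write $T(a)=\mathbb E\langle y,a\rangle^k$, and let $\mathsf T=\mathbb E\,y(y^{\otimes(k-1)})^\top$ be the $d\times d^{k-1}$ flattening of the moment tensor.

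The plan is to run tensor power iteration inside the pseudo-expectation. Its monotonicity, classical for actual vectors [Boy], makes the last iterate large. But the last iterate is a fixed tensor applied to many copies of the first, and a fixed tensor is controlled by the true moment bound.

**Lemma 3.1** (standard tensorization). For independent copies $y_1,\dots,y_r$ of $y$ and any tensor $\Psi$ of order $r$,
$$\mathbb E\langle\Psi,y_1\otimes\dots\otimes y_r\rangle^k\le\|\Psi\|_F^k.$$
Also $\mathbb E|y|^k\le d^m$.

*Proof.* Let $g_a$ be the $a$-th slice of $\Psi$ evaluated at $y_2,\dots,y_r$. Integrating over $y_1$ bounds the left side by $\mathbb E(\sum_ag_a^2)^m$. By Minkowski's inequality this is at most $(\sum_a\|g_a\|_{L_k}^2)^m$, and induction finishes the proof. The same use of Minkowski's inequality on the coordinates of $y$ gives the second claim. ∎

Define $v_0=0$ and $v_{j+1}=(k-1)v_j+1$, so that $(k-1)^j=(k-2)v_j+1$. Let $J$ be minimal with $v_J\ge1/\eta$. Set
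$$v=v_J,\qquad r=(k-1)^J,\qquad h=kv_{J+1}+2,\qquad \ell=k(h+1).$$
Then $v_{J+1}=v+r\le k^2/\eta$, so $\ell=O(k^4/\eta)$.

**Lemma 3.2.** If $\|\mathsf T\|\le\tau$, then
$$(\tilde{\mathbb E}\,T(u))^{1/k}\le\max\big\{1,\ (d^{1/(4v)}\tau)^{1/(2k-2)}\big\}.$$

*Proof.* Abbreviate $T=T(u)$. Define vectors of rational functions by
$$a_0=u,\qquad a_{j+1}=\mathsf Ta_j^{\otimes(k-1)}/T\qquad(0\le j\le J).$$
The vector $a_j$ has denominator $T^{v_j}$ and is homogeneous of degree at most $1$.

Put $\mathcal L[f]=\tilde{\mathbb E}[T^hf]$. In every use below, $T^h$ clears the denominators and the resulting degree is at most $\ell$. Since $T$ is SoS, both $\mathcal L$ and $\mathcal L[\,\cdot\,/T]$ are nonnegative on the squares that occur.

*The last iterate is large.* Let $N_j=\mathcal L|a_j|^2$ and $S_j=\mathcal L[T(a_j)/T]$. We have the identities
$$T(a_j)/T=\langle a_j,a_{j+1}\rangle,\qquad |a_{j+1}|^2=\mathbb E\big[\langle y,a_j\rangle^{k-1}\langle y,a_{j+1}\rangle\big]/T.$$
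Applying AM–GM to each gives
$$2S_j\le N_j+N_{j+1},\qquad kN_{j+1}\le(k-1)S_j+S_{j+1}.$$
The constraint $|u|^2\le1$ gives $N_0\le\mathcal L1=S_0$. By induction,
$$N_0\le S_0\le N_1\le S_1\le\dots\le N_{J+1}.$$
In particular $\tilde{\mathbb E}T^h\le N_{J+1}$.

*An upper bound on the last iterate.* Let $p=\mathbb E\langle y,u\rangle^{k-1}y$, so that $a_1=p/T$. Then
$$a_{J+1}=\Psi p^{\otimes r}/T^{v+r},$$
where the $d\times d^r$ matrix $\Psi$ composes $v$ copies of $\mathsf T$ along a complete $(k-1)$-ary tree. Thus $\|\Psi\|\le\tau^v$ and $\|\Psi^\top\Psi\|_F\le\sqrt d\,\tau^{2v}$.

Take independent copies $y_1,\dots,y_{2r}$ of $y$, and set
$$f=\prod_{i=1}^{2r}\langle y_i,u\rangle,\qquad g=\langle\Psi^\top\Psi,\ y_1\otimes\dots\otimes y_{2r}\rangle.$$
Then $|\Psi p^{\otimes r}|^2=\mathbb E f^{k-1}g$ and $\mathbb Ef^k=T^{2r}$. The variable $g$ does not involve $u$, so Lemma 3.1 gives $\|g\|_{L_k}\le\sqrt d\,\tau^{2v}$.

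Let $h'=h-2v-2r\ge0$. Apply (1) to the functional $\tilde{\mathbb E}[T^{h'}\mathbb E(\cdot)]$:
$$\tilde{\mathbb E}T^h\le N_{J+1}\le(\tilde{\mathbb E}T^{h'+2r})^{1-1/k}(\tilde{\mathbb E}T^{h'})^{1/k}\sqrt d\,\tau^{2v}.$$

Put $\kappa=(\tilde{\mathbb E}T^h)^{1/h}$. Since $h$ is even, (1) gives $\tilde{\mathbb E}T^j\le\kappa^j$ for $j\le h$. If $\kappa\le1$ we are done. Otherwise the last display gives
$$\kappa^{2v+2r/k}\le\sqrt d\,\tau^{2v}.$$
As $r\ge(k-2)v$, we get $\kappa^{(2k-2)/k}\le d^{1/(4v)}\tau$. Finally, $\tilde{\mathbb E}T\le\kappa$. ∎

*Proof of Theorem 2.* For an independent copy $y'$ of $y$,
$$\|\mathsf T\|_F^2=\mathbb E\langle y,y'\rangle^k\le\mathbb E|y|^k\le d^m.$$
So at least half of the $d$ singular values of $\mathsf T$ are at most $\sqrt2\,d^{(k-2)/4}$. Let $V_0$ be the span of their left singular vectors. The flattening for the projection of $y$ onto $V_0$ has norm at most $\sqrt2\,d^{(k-2)/4}$.

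Repeat with the projection of $y$ onto $V_0^\perp$, which still satisfies the moment bound. We obtain $\mathbb R^d=\bigoplus_iV_i$ and numbers $1\le d_i\le d/2^i$, such that $\dim V_i\le d_i$ and the flattening on $V_i$ has norm at most $\sqrt2\,d_i^{(k-2)/4}$. Lemma 3.2 and Minkowski's inequality give
$$(\tilde{\mathbb E}T)^{1/k}\le\sum_{i\ge0}2(d/2^i)^{\beta_k+\eta}\le36\,d^{\beta_k+\eta},$$
using $\beta_k\ge1/12$. ∎

## 4. A certificate with the square root of the sampling error

With $j=m$, inequality (3) has error term about $R^m/n$. This is unavoidable, since $u$ can point at a single sample. We replace the $k$-th moment by a damped version whose error term is about $\sqrt{R^m/n}$.

Let $\alpha=8\varepsilon$. Call a pseudo-expectation in variables $u\in\mathbb R^D$ and $z\in\mathbb R^n$ **admissible** if it has degree $\ell\ge k$ and satisfies
$$|u|^2\le1,\qquad |z|^2\le\alpha n,\qquad z_i^2\le1\quad(i\le n).$$
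These constraints imply $\tilde{\mathbb E}|z|^2|u|^{k-2}\le\alpha n$ and $\tilde{\mathbb E}|z|^k\le(\alpha n)^m$. Define
$$P_s(z,t)=2s^{2-m}zt^m-s^{4-k}z^2t^{k-2},$$
$$\operatorname{val}_s(y_1,\dots,y_n)=\sup_{\tilde{\mathbb E}\text{ admissible}}\ \frac1n\sum_i\tilde{\mathbb E}P_s(z_i,\langle y_i,u\rangle).$$
Substituting $0$ for some of the $z_i$ preserves admissibility. Hence $\operatorname{val}_s$ also bounds the average of the positive parts of the summands.

We need two properties of $P_s$. First, if $|t|\ge s$ and $b\in[0,1]$, then
$$z=b(s/t)^{m-2}\quad\text{satisfies}\quad z^2\le b\quad\text{and}\quad P_s(z,t)=(2b-b^2)t^2\ge bt^2.\tag{4}$$
Second,
$$P_s\preceq s^2z^2+s^{2-k}t^k,\qquad P_s\preceq s^2z^2+s^{4-k}t^{k-2}.\tag{5}$$
By scaling it suffices to check (5) at $s=1$. The two differences are
$$(z-t^m)^2+z^2t^{k-2}\qquad\text{and}\qquad(zt-t^{m-1})^2+z^2(1-t^2+t^{k-2}).$$
Both are SoS, because $1-t^2+t^{k-2}$ is a nonnegative univariate polynomial.

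**Proposition 4.1.** Let $y_1,\dots,y_n$ be independent copies of $y\in\mathbb R^D$, where
$$|y|^2\le R,\qquad \mathbb E\langle y,u\rangle^k\preceq|u|^k,\qquad n\ge\max(D,R^{m-1}).$$
Call a pair $i\ne j$ *large* if $\langle y_i,y_j\rangle^2>nR^{2-m}$. With high probability the following holds. If
$$\sum_{j:\ (i,j)\text{ large}}\langle y_i,y_j\rangle^2\le\alpha nR\quad\text{for every }i,\tag{6}$$
then $\operatorname{val}_s=O(\alpha s^2+R/n)$ whenever $\alpha s^k\ge K:=1+\Lambda\sqrt{R^m/n}$.

The proof applies Cauchy–Schwarz on one tensor mode and then regroups the variables, a device familiar from tensor PCA [HSS] and overcomplete tensor decomposition [GM]. Steps 1–3 let us use it without independent coordinates or subgaussian tails.

*Proof.* Write $t_i=\langle y_i,u\rangle$ and $U=u^{\otimes(m-1)}$. All random events below concern only the sample, so the bounds hold for every admissible $\tilde{\mathbb E}$ at once.

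**Step 1: split the features.** Let $\phi=y^{\otimes m}$ and $M=\mathbb E\phi\phi^\top$. Let $\Pi$ project onto the eigenvectors of $M$ with eigenvalue above $\Lambda R^m/n$. Put $H=\Pi\phi$ and $A=\phi-H$, and write $\phi_i,H_i,A_i$ for their values at $y_i$.

All three vectors have squared norm at most $R^m$ and second moment matrix at most $M$. Since $\phi^\top M\phi\le|y|^k\le R^m$, we also have $|H|^2\le n/\Lambda$. By (2),
$$\sum_iH_iH_i^\top\preceq2nM+nI,\qquad \sum_iA_iA_i^\top\preceq3\Lambda R^mI.\tag{7}$$

From now on, view $\phi,H,A$ as $D\times D^{m-1}$ matrices. Define
$$F=\frac1n\tilde{\mathbb E}\sum_iz_it_i^m,\qquad G=\frac1n\tilde{\mathbb E}\sum_iz_i^2t_i^{k-2},\qquad w=\frac1n\sum_iz_iA_iU.$$
By (7), $\tilde{\mathbb E}\sum_i\langle H_i,u^{\otimes m}\rangle^2\le3n$. Since $t_i^m=\langle H_i,u^{\otimes m}\rangle+\langle u,A_iU\rangle$, Cauchy–Schwarz gives
$$F\le\sqrt{3\alpha}+(\tilde{\mathbb E}|w|^2)^{1/2}.\tag{8}$$
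Because $A_iU=t_i^{m-1}y_i-H_iU$, the diagonal terms of $\tilde{\mathbb E}|w|^2$ satisfy
$$\frac1{n^2}\sum_i\tilde{\mathbb E}z_i^2|A_iU|^2\le\frac{2R}nG+2\alpha.\tag{9}$$

**Step 2: a population bound.** Let $V$ be a matrix with $D$ rows whose entries are linear forms in $z$, with $\|V\|_F^2\le b|z|^2$. We claim that for each $N\in\{\phi,H,A\}$, evaluated at a fresh copy of $y$,
$$\tilde{\mathbb E}\,\mathbb E|V^\top NU|^2\le kb\alpha n.\tag{10}$$

Each entry of $V^\top NU$ is linear in $N$, and the second moment matrix of $N$ is at most $M$. So it suffices to treat $N=\phi$. Let $g$ be a standard Gaussian vector. By (1) and the certificate for $y$,
$$\tilde{\mathbb E}\,\mathbb E|V^\top\phi U|^2=\tilde{\mathbb E}\,\mathbb E\langle y,Vg\rangle^2\langle y,u\rangle^{k-2}\le\big(\tilde{\mathbb E}\,\mathbb E_g|Vg|^k\big)^{2/k}.$$

By Wick's formula, $\mathbb E_g|Vg|^k$ is a sum of $(k-1)!!\le k^m$ products of traces $\operatorname{tr}[(V^\top V)^j]$, with the exponents in each product summing to $m$. Each trace is the squared Frobenius norm of an alternating product of $j$ factors $V,V^\top$. By Lagrange's identity it is $\preceq\|V\|_F^{2j}$. Hence $\mathbb E_g|Vg|^k\preceq(kb|z|^2)^m$, which proves (10).

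**Step 3: a bound on pairs.** We claim that
$$\tilde{\mathbb E}\sum_{i\ne j}z_j^2|A_j^\top A_iU|^2=O(\Lambda\alpha n^2R^m).\tag{11}$$
Write
$$A_j^\top A_i=\phi_j^\top\phi_i\mathbf 1_{\rm large}+\phi_j^\top\phi_i\mathbf 1_{\rm not\ large}-H_j^\top\phi_i-A_j^\top H_i.$$
It suffices to bound the contribution of each of the four terms.

For the first, $|\phi_j^\top\phi_iU|^2\preceq R^{m-1}\langle y_i,y_j\rangle^2t_i^{k-2}$. Use $z_j^2\le1$, then (6), then (3) and (1). The contribution is at most
$$\alpha nR^m\sum_i\tilde{\mathbb E}t_i^{k-2}\le\alpha nR^m(2n+\Lambda R^{m-1})\le3\Lambda\alpha n^2R^m.$$

Let $C_{ij}$ be any of the other three terms. Then $\|C_{ij}\|^2\le nR^m$. Conditioning on $y_j$ and applying (2) gives
$$\sum_{i\ne j}C_{ij}^\top C_{ij}\preceq2n\,\mathbb E_{y_i}[C_{ij}^\top C_{ij}]+\Lambda nR^mI.$$
Drop any indicator inside the expectation, evaluate the quadratic form at $z_jU$, and sum over $j$. Now apply (10) with $b=R^m$ and $V=[z_1N'_1\,|\cdots|\,z_nN'_n]$, where $N'\in\{\phi,H,A\}$ is the left factor of the term. The contribution is at most $(2k+\Lambda)\alpha n^2R^m$. This proves (11).

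**Step 4: the off-diagonal terms.** Label the indices by distinct nonzero vectors of $\mathbb F_2^a$, where $2^a\le2n$. Consider the $2^a$ sets $J=\{i:\langle x,i\rangle=0\}$, for $x\in\mathbb F_2^a$. Each ordered pair $i\ne j$ has $i\in J$ and $j\notin J$ for exactly one quarter of them. So the off-diagonal part of $n^2|w|^2$ is four times the average of
$$\mathcal O_J=\sum_{i\in J,\ j\notin J}z_iz_j\langle A_iU,A_jU\rangle.$$

Fix $J$ and let $\chi=(z_iU)_{i\in J}$. For $j\notin J$, let $E_j$ be the block row with blocks $A_i^\top A_j$, $i\in J$. Then
$$\mathcal O_J=\sum_{j\notin J}\langle z_jU,E_j\chi\rangle.$$
Set $\theta=knR^m$, $\Delta_j=\theta I+E_jE_j^\top$ and $W_j=E_j^\top\Delta_j^{-1}E_j$. By Cauchy–Schwarz,
$$(\tilde{\mathbb E}\mathcal O_J)^2\le\Big(\tilde{\mathbb E}\sum_{j\notin J}z_j^2U^\top\Delta_jU\Big)\Big(\tilde{\mathbb E}\sum_{j\notin J}\chi^\top W_j\chi\Big).$$
Since $U^\top E_jE_j^\top U=\sum_{i\in J}|A_j^\top A_iU|^2$, the first factor is $O(\Lambda\alpha n^2R^m)$ by (11).

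Given $(y_i)_{i\in J}$, the matrices $W_j$ are independent. They satisfy $0\preceq W_j\preceq I$ and $W_j\preceq E_j^\top E_j/\theta$. By (2),
$$\sum_{j\notin J}W_j\preceq\frac{2n}\theta\,\mathbb E_{y_j}[E_j^\top E_j]+\Lambda I.$$
Now $E_j\chi=V^\top A_jU$ for $V=\sum_{i\in J}z_iA_i$, and (7) gives $\|V\|_F^2\le3\Lambda R^m|z|^2$. By (10), the second factor is at most $6\Lambda\alpha n+\Lambda\alpha n$. Therefore
$$\tilde{\mathbb E}\mathcal O_J/n^2=O\big(\alpha\Lambda\sqrt{R^m/n}\big).$$

**Step 5: conclusion.** Together with (8) and (9), this gives $F\le O(\sqrt{\alpha K})+\sqrt{2RG/n}$. Completing the square in $s^{2-m}\sqrt G$, the objective satisfies
$$2s^{2-m}F-s^{4-k}G\le O\big(s^{2-m}\sqrt{\alpha K}\big)+2R/n=O(\alpha s^2+R/n).\qquad∎$$

## 5. The algorithm and the proof of Theorem 1

We use filtering [DKKLMS] with scores computed by SoS, as in [KSt]. Lift each observed point to $\tilde Y_i=(1,x_i)\in\mathbb R^D$, where $D=d+1$. The algorithm has parameters $s,\delta,\ell$, and starts with weights $w_i=1$.

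1. Let $Q=\frac1n\sum_iw_i\tilde Y_i\tilde Y_i^\top$.
2. Maximize $\frac1n\sum_iw_i\tilde{\mathbb E}P_s(z_i,\langle\tilde Y_i,u\rangle)$ over degree-$\ell$ pseudo-expectations satisfying $u^\top Qu\le\frac12$, $|z|^2\le\alpha n$ and $z_i^2\le1$.
3. If the maximum is at most $2\delta$, output the weighted mean and covariance.
4. Otherwise let $\tau_i=\max\{0,\tilde{\mathbb E}P_s(z_i,\langle\tilde Y_i,u\rangle)\}$. Multiply each $w_i$ by $1-\tau_i/\max_{j:w_j>0}\tau_j$, and repeat.

Each update sets a new weight to zero, so there are at most $n$ updates.

The algorithm is affine equivariant, so we may assume $\mu=0$ and $\Sigma=I$. Then $Y=(1,X)$ has $\mathbb EYY^\top=I$. Since $(a+b)^k\preceq2^{k-1}(a^k+b^k)$ and $B\ge1$, after doubling $B$ we have $\mathbb E\langle Y,u\rangle^k\le B^k|u|^k$. This bound is SoS when $X$ is certified. Doubling $B$ changes only absolute constants.

Choose $\bar R$ with $\Pr[|Y|^2>\bar R]\le\varepsilon$, and let $\bar Y_i=Y_i\mathbf 1\{|Y_i|^2\le\bar R\}$ be the truncated clean samples. Put $\hat Q=\frac1n\sum_i\bar Y_i\bar Y_i^\top$. When $n\ge\Lambda\bar R$, the matrix Bernstein inequality [Tro] gives
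$$\|\hat Q-\mathbb E\hat Q\|\le\xi:=O\big(\sqrt{\Lambda\bar R/n}\big).$$

**Lemma 5.1.** Suppose that at most $3\varepsilon n$ samples are truncated, that $s\ge B\varepsilon^{-1/k}$, and that
$$\delta\ge\max\{\alpha s^2,\ \operatorname{val}_s(\bar Y_1,\dots,\bar Y_n)\}.$$
If $\delta,\xi\le1/20$, the algorithm has mean error $O(\sqrt{\varepsilon\delta}+\xi)$ and covariance error $O(\delta+\xi)$.

*Proof.* Let $e_0$ be the added coordinate. By Hölder's inequality, truncation changes $\mathbb EYY^\top$ by at most $B^2\varepsilon^{1-2/k}$ in norm, and its $e_0$ column by at most $B\varepsilon^{1-1/k}$. Thus
$$\|\hat Q-I\|\le\delta+\xi,\qquad |(\hat Q-I)e_0|\le\sqrt{\varepsilon\delta}+\xi.$$

Let $b_i\in[0,1]$ have sum at most $\alpha n$, and fix a unit vector $u$. In $\frac1n\sum_ib_i\langle\bar Y_i,u\rangle^2$, the terms with $|\langle\bar Y_i,u\rangle|<s$ contribute at most $\alpha s^2$. By (4), the others contribute at most $\operatorname{val}_s$. Hence
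$$\frac1n\sum_ib_i\bar Y_i\bar Y_i^\top\preceq2\delta I.\tag{12}$$

Let $\mathcal G$ be the set of indices that are neither corrupted nor truncated, so $|\mathcal G^c|\le4\varepsilon n$. We maintain the invariant
$$\sum_{i\in\mathcal G}(1-w_i)\le\sum_{i\notin\mathcal G}(1-w_i).$$
Under it, the numbers $b_i=1-w_i\mathbf 1_{\mathcal G}(i)$ sum to at most $\alpha n$. Write $Q=\hat Q-Q_-+Q_+$, where
$$Q_-=\frac1n\sum_ib_i\bar Y_i\bar Y_i^\top,\qquad Q_+=\frac1n\sum_{i\notin\mathcal G}w_i\tilde Y_i\tilde Y_i^\top.$$

By (12), $Q_-\preceq2\delta I$, and so $Q\succeq I/2$. The pseudo-expectation in step 2 is therefore admissible, which gives $\sum_{i\in\mathcal G}w_i\tau_i\le\delta n$. If an update occurs, then $\sum_iw_i\tau_i>2\delta n$. So more weight is removed outside $\mathcal G$ than inside, and the invariant persists.

At termination, take any $u$ with $u^\top Qu=\frac12$. Use (4) with $b=1$ for those $i\notin\mathcal G$ with $|\langle\tilde Y_i,u\rangle|\ge s$, and set the other $z_i$ to zero. This point is feasible in step 2, so $u^\top Q_+u\le\alpha s^2+2\delta\le3\delta$.

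Thus $Q_+\preceq6\delta Q$, which implies $Q\preceq2I$ and $Q_+\preceq12\delta I$. Since also $e_0^\top Q_\pm e_0\le\alpha$, Cauchy–Schwarz gives $|Q_\pm e_0|=O(\sqrt{\varepsilon\delta})$. We conclude that
$$\|Q-I\|=O(\delta+\xi),\qquad |(Q-I)e_0|=O(\sqrt{\varepsilon\delta}+\xi).$$
Dividing by the total weight $e_0^\top Qe_0\in[1-\alpha,1]$ and centering proves the lemma. ∎

It remains to bound $\operatorname{val}_s$ in each case. Put $y=Y/B$ and $s_0=s/B$, and note that $P_s(z,Bt)=B^2P_{s_0}(z,t)$. Multiplying $y$ by an indicator preserves its moment bound and its certificate.

### Proof of (a)

Let $R_0=D\varepsilon^{-1/m}$ and $\bar R=B^2R_0$. By Lemma 3.1 and Markov's inequality, the truncation probability is at most $\varepsilon$. By (2), at most $2\varepsilon n+\Lambda\le3\varepsilon n$ samples are truncated. The assumption on $n$ gives $\xi=O(B\varepsilon^{1-1/k})=O(\varepsilon s)$.

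Set
$$\rho=1+\frac{\lambda d^m}{\varepsilon n},\qquad L=\rho^{(k-2)/(k+2)},\qquad R=D(\varepsilon L)^{-1/m}.$$
Since $1\le L\le\rho\le D$, we have $1\le R\le R_0$. Also $n\ge\Lambda R_0^{m-1}/\varepsilon$. As $P_s(z,0)=0$, we may bound separately the contributions of two groups of samples.

*Samples with $|y|^2\le R$.* Apply Proposition 4.1 to $y\mathbf 1\{|y|^2\le R\}$. To check (6), put $\nu=n/R^{m-1}\ge\Lambda/\varepsilon$ and condition on $y_i$. A pair is large when $\langle y_i,y_j\rangle^2>R\nu$. So each summand in (6) is at most $R^2$ and has mean at most $R^m/(R\nu)^{m-1}\le R/\nu$. By (2), the sum is at most $2nR/\nu+\Lambda R^2\le\alpha nR$.

Moreover,
$$\Lambda\sqrt{R^m/n}\le\sqrt{\rho/L}=\rho^{2/(k+2)}=\varepsilon s_0^k.$$
Hence $K\le\alpha s_0^k$, and this group contributes $O(\varepsilon s_0^2+R/n)=O(\varepsilon s_0^2)$.

*Samples with $R<|y|^2\le R_0$.* This event has probability at most $\varepsilon L$. By (1),
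$$\tilde{\mathbb E}\,\mathbb E\big[\mathbf 1\{|y|^2>R\}\langle y,u\rangle^{k-2}\big]\le(\varepsilon L)^{2/k}=\varepsilon s_0^{k-2}.$$
The error term in (3) is $\Lambda R_0^{m-1}/n\le\varepsilon$. By the second inequality in (5), this group contributes at most $\alpha s_0^2+3\varepsilon s_0^2$.

Lemma 5.1 with $\delta=O(\varepsilon s^2)$ proves (a). ∎

### Proof of (b)

Let $\kappa=1+\sigma\Lambda$. For each fixed unit $u$, $\Pr[|\langle Y,u\rangle|>\kappa]\le2e^{-\Lambda}$. Take $\bar R=\kappa^2D$ and $R=\bar R/B^2$. By a union bound over coordinates, the truncation probability is below $1/n\le\varepsilon$, and no sample is truncated.

Conditioning on one member of each pair gives $\langle y_i,y_j\rangle^2\le\kappa^2R\le nR^{2-m}$ for all $i\ne j$. So there are no large pairs. Since $\Lambda^2R^m\le\lambda_\sigma d^m$, we have $K\le\alpha s_0^k$.

Proposition 4.1 lets us take $\delta=O(\varepsilon s^2+\kappa^2D/n)$. Also $\xi=O(\sqrt{\lambda_\sigma d/n})$. Apply Lemma 5.1. ∎

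### Proof of (c)

Truncate at $R_0$ as in (a). Let $\Gamma=36D^{\beta_k+\eta}$. Run the algorithm with the degree from Theorem 2 and with $s_0=\Gamma\varepsilon^{-1/k}$, which is within a constant factor of the stated value.

Theorem 2, inequality (3) and the first inequality in (5) bound the value for the truncated $y_i$ by
$$\alpha s_0^2+s_0^{2-k}\big(2\Gamma^k+\Lambda R_0^m/n\big)=O(\varepsilon s_0^2).$$
Apply Lemma 5.1. ∎

## 6. Matching low-degree lower bounds

Say that accuracy $s$ is **$q$-hard** for a class of distributions if there are members $X_0$ and $(X_v)_{v\in S^{d-1}}$ of the class, and noise distributions $N_v$, with two properties.

- All covariances lie between $I/2$ and $3I$. The means of $X_0$ and $X_v$ differ by $\Omega_k(\varepsilon s)$, and their covariances differ by $\Omega_k(\varepsilon s^2)$ in operator norm.
- Every polynomial $f$ of degree at most $q$ in $n$ samples satisfies $|\mathbb E_1f-\mathbb E_0f|\le0.01\sqrt{\operatorname{Var}_0f}$. Under $\mathbb E_0$ the samples come from $X_0$. Under $\mathbb E_1$ they come from the mixture $(1-\varepsilon)X_v+\varepsilon N_v$, for one uniformly random $v$.

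An estimator with accuracy much better than $s$ would distinguish these two cases. As always, a low-degree bound is evidence of computational hardness, not a bound against all algorithms.

**Theorem 3.** For each $k$ there is $c_k>0$ such that the following holds for $\varepsilon\le c_k$ and $q\ge1$, with $d_*=d/q$.

**(a)** If $d^{m-1}/\varepsilon^2\le n\le c_kd_*^m/\varepsilon$, then
$$s=\min\Big\{\varepsilon^{-1/(k-2)},\ \varepsilon^{-1/k}\Big(\frac{d_*^m}{\varepsilon n}\Big)^{\frac2{k(k+2)}}\Big\}$$
is $q$-hard for the $k$-certifiably $O(1)$-subgaussian distributions of [KS].

**(b)** If $\varepsilon^{-2}\le n\le c_kd_*^m$, then
$$s=\min\Big\{\varepsilon^{-1/(k-2)},\ \varepsilon^{-1/k}\Big(\frac{d_*^m}{n}\Big)^{\frac1{2k}}\Big\}$$
is $q$-hard for $O(1)$-subgaussian distributions.

For $q=\operatorname{polylog}d$, Theorem 1 matches these bounds up to logarithms. It attains the second term of each minimum directly. For $k\ge6$ it attains the first term when run with $k-2$ in place of $k$. For $k=4$ the first term corresponds to constant covariance error.

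*Proof.* We use the hidden-direction construction of [DKS] and a Hermite calculation as in [MW]. To obtain (a), we hide the direction in a rare, high-variance part of the population.

**Parameters.** Choose constants $c_1\gg c_2\gg c_k$, all sufficiently small in terms of $k$. We pick $p\in[\varepsilon,1]$ and $r\ge2$ with $p^{-1/k}r=c_2s$ and
$$r^{k-2}\le c_1p/\varepsilon,\qquad r^4\le c_1d_*,\qquad pn\big(1+\varepsilon^2r^{2k}/p^2\big)\le c_1d_*^m.\tag{13}$$

For (b), take $p=1$ and $r=c_2s$. The middle condition follows from $n\varepsilon^2\ge1$, and the other two are immediate.

For (a), let $\rho=d_*^m/(\varepsilon n)$, so that $1/c_k\le\rho\le d_*$. Take
$$L=\min\{1/\varepsilon,\ \rho^{(k-2)/(k+2)}\},\qquad p=\varepsilon L,\qquad r=c_2L^{1/(k-2)}.$$
The first two conditions are immediate. The left side of the third, divided by $d_*^m$, equals
$$L/\rho+c_2^{2k}L^{(k+2)/(k-2)}/\rho\le c_k^{4/(k+2)}+c_2^{2k}\le c_1.$$

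**A one-dimensional law.** Put $\varepsilon'=\varepsilon/p$. Let $\nu$ be supported on $\{r,-2r\}$, with masses in the ratio $2^{k-1}:1$. Its $(k-1)$-th moment is zero, its mean is at least $2r/3$, and its second moment is at least $r^2$.

Let $\varphi$ be the standard Gaussian density. There is a unique polynomial $g$ of degree less than $k$ with
$$\int_{-1}^1x^jg(x)\,dx=\varepsilon'(\mathbb E_\varphi x^j-\mathbb E_\nu x^j)\qquad(0\le j<k).$$
The right sides are $O_k(\varepsilon'r^{k-2})=O_k(c_1)$, so $|g|=O_k(c_1)$ on $[-1,1]$. Hence
$$\pi'=\varphi+g\mathbf 1_{[-1,1]}/(1-\varepsilon')$$
is a probability density between $\varphi/2$ and $3\varphi/2$. The law $\pi=(1-\varepsilon')\pi'+\varepsilon'\nu$ matches the first $k-1$ Gaussian moments.

**The distributions.** Take the vector with law $\pi$ along $v$ and an independent standard Gaussian on $v^\perp$, and multiply it by $p^{-1/k}$. Call the resulting law $\mathcal P_v(\pi)$. Define the mixtures
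$$X_0=(1-p)N(0,I)+pN(0,p^{-2/k}I),$$
$$X_v=\frac{(1-p)N(0,I)+(p-\varepsilon)\mathcal P_v(\pi')}{1-\varepsilon},\qquad N_v=\mathcal P_v(\nu).$$

The contaminated law is $(1-p)N(0,I)+p\mathcal P_v(\pi)$. Like $X_0$, it has mean zero and covariance $\omega I$, where $\omega=1-p+p^{1-2/k}\in[1,2]$. Subtracting the contribution of $N_v$ shows that $X_v$ has mean of norm at least $\frac23\varepsilon c_2s$. It also shows that the variance of $X_v$ along $v$ is at most $\omega-\frac12\varepsilon(c_2s)^2$, and that its covariance is at most $3I$.

The bounds on $\pi'$ show that the covariance is at least $I/2$, and that the directional $L_j$ norms are $O(\sqrt j)$ for even $j\le k$. When $p=1$ this holds for all $j$.

These moment bounds are certified. By rotational symmetry, each slack polynomial is a nonnegative binary form in $a=\langle u,v\rangle$ and $b=|u-av|$, and it is even in $b$. Write it as a sum of squares and average over $b\mapsto-b$. The result is a sum of terms $f(a,b^2)^2$ and $b^2f(a,b^2)^2$, which is SoS in $u$.

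**Indistinguishability.** The orthonormal Hermite polynomials satisfy $|h_j(x)|\le(1+|x|)^j$, by their three-term recurrence. Thus $a_j=\mathbb E_\pi h_j$ vanishes for $1\le j<k$, and $|a_j|\le\frac32+\varepsilon'(3r)^j$ for all $j$. By (13),
$$\Delta:=\sum_{j\ge k}a_j^2d_*^{-j/2}=O_k\big((1+\varepsilon'^2r^{2k})d_*^{-m}\big),\qquad\text{so}\qquad pn\Delta=O_k(c_1).$$

Condition on which samples come from the component of weight $p$. These labels have the same law under both hypotheses. Suppose there are $n_1$ such samples, and rescale them by $p^{1/k}$. The null law is now standard Gaussian. For its Hermite basis $(h_{\mathbf i})$ and independent uniform $v,v'$,
$$\sum_{|\mathbf i|\le q}(\mathbb E_1h_{\mathbf i})^2=\sum_{j_1+\dots+j_{n_1}\le q}\Big(\prod_ia_{j_i}^2\Big)\,\mathbb E\langle v,v'\rangle^{\sum_ij_i}\le(1+\Delta)^{n_1}.$$
Here we used $0\le\mathbb E\langle v,v'\rangle^t\le(t/d)^{t/2}$.

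Remove the constant term, apply Cauchy–Schwarz to the Hermite coefficients of $f$, and apply it again to the average over labels. This gives
$$|\mathbb E_1f-\mathbb E_0f|^2\le\big((1+p\Delta)^n-1\big)\operatorname{Var}_0f\le10^{-4}\operatorname{Var}_0f.\qquad∎$$

## References

- [Boy] D. W. Boyd. The power method for $\ell^p$ norms. *Linear Algebra Appl.*, 1974.
- [DHPT1] I. Diakonikolas, S. B. Hopkins, A. Pensia, S. Tiegel. SoS certifiability of subgaussian distributions and its algorithmic applications. arXiv:2410.21194.
- [DHPT2] I. Diakonikolas, S. B. Hopkins, A. Pensia, S. Tiegel. SoS certificates for sparse singular values and their applications: robust statistics, subspace distortion, and more. arXiv:2412.21203.
- [DKKLMS] I. Diakonikolas, G. Kamath, D. Kane, J. Li, A. Moitra, A. Stewart. Robust estimators in high dimensions without the computational intractability. FOCS 2016.
- [DKS] I. Diakonikolas, D. Kane, A. Stewart. Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. FOCS 2017.
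- [GM] R. Ge, T. Ma. Decomposing overcomplete 3rd order tensors using sum-of-squares algorithms. APPROX/RANDOM 2015.
- [HSS] S. B. Hopkins, J. Shi, D. Steurer. Tensor principal component analysis via sum-of-squares proofs. COLT 2015.
- [HT] S. B. Hopkins, S. Tiegel. Algorithms with polynomially-improved approximation factors for the $2\to q$ norm, and applications. arXiv:2605.25303.
- [KS] P. K. Kothari, D. Steurer. Outlier-robust moment-estimation via sum-of-squares. arXiv:1711.11581.
- [KSt] P. K. Kothari, J. Steinhardt. Better agnostic clustering via relaxed tensor norms. arXiv preprint, 2017.
- [MW] C. Mao, A. S. Wein. Optimal spectral recovery of a planted vector in a subspace. arXiv preprint, 2021.
- [Sto] A. Storozhenko. On the SoS certifiability of log-concave distributions. arXiv:2609.30105.
- [Tro] J. A. Tropp. User-friendly tail bounds for sums of random matrices. *Found. Comput. Math.*, 2012.
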